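# Gaussian Gabor Frames: The Hexagonal Lattice Optimizes Both Frame Bounds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, among all planar lattices of any fixed density $\delta>1$, the hexagonal lattice is the unique maximizer of the lower frame bound and also the unique minimizer of the upper frame bound of the Gaussian Gabor system. This settles the strong form of the conjecture of Strohmer and Beaver. The corresponding statements for Bessel and Riesz bounds hold at densities $\delta\le1$. The proof rests on a Steiner symmetrization principle for the Gaussian pre-Gramian.

## 1. Introduction and results

### 1.1. Gabor frames

Let $\varphi(t)=2^{1/4}e^{-\pi t^2}$, and let $\Lambda\subset\mathbb R^2$ be a lattice of density $\delta=\operatorname{vol}(\mathbb R^2/\Lambda)^{-1}$. The Gaussian Gabor system is
$$\mathcal G(\varphi,\Lambda)=\{\varphi_\lambda(t)=e^{2\pi i\lambda_2t}\varphi(t-\lambda_1):\lambda\in\Lambda\}.$$
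We denote by $A(\Lambda)$ and $B(\Lambda)$ the best constants in
$$A(\Lambda)\|f\|^2\le\sum_{\lambda\in\Lambda}|\langle f,\varphi_\lambda\rangle|^2\le B(\Lambda)\|f\|^2,\qquad f\in L^2(\mathbb R).$$
By the theorem of Lyubarskii and Seip–Wallstén [12, 15], $A(\Lambda)>0$ exactly when $\delta>1$. For rectangular lattices, de Dios Pont, Gröchenig, Liehr, Shafkulovska and Taylor [3] recently extended this characterization to every continuous, integrable, totally positive window.

### 1.2. Optimal lattices

These theorems decide which lattices give frames, but not which of the frames is best. Strohmer and Beaver [16] conjectured in 2003 that the hexagonal lattice minimizes $B/A$ at each density.

A stronger conjecture asserts that it optimizes $A$ and $B$ *separately* [5, Conj. III.2]. Faulhuber and Strohmer [8] call these two problems quantum covering and quantum packing. Optimality of the quotient implies neither statement. For other totally positive windows, the rectangular lattices optimizing $A$, $B$ and $B/A$ can all be different [6].

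### 1.3. Main result

Let $\Lambda_h$ be a hexagonal lattice of the same density as $\Lambda$.

**Theorem 1.1.** *For every lattice $\Lambda$ of density $\delta>1$,*
$$A(\Lambda)\le A(\Lambda_h)\qquad\text{and}\qquad B(\Lambda_h)\le B(\Lambda).$$
*Equality in either inequality holds only if $\Lambda$ is a rotation of $\Lambda_h$.*

In particular, $B/A$ is minimal for $\Lambda_h$. The remaining densities are covered as follows.

**Theorem 1.2.** *For $\delta\le1$, the hexagonal lattice uniquely minimizes $B(\Lambda)$. For $\delta<1$, it uniquely maximizes the lower Riesz bound of $\mathcal G(\varphi,\Lambda)$.*

Under the Bargmann transform, the two theorems identify the best lattices for sampling and interpolation in the Fock space.

### 1.4. Previous work

At integer densities the frame operator is a multiplication operator, and the frame bounds are extrema of lattice theta functions. Faulhuber and Steinerberger [7] used this to treat rectangular lattices. For even integer densities, Faulhuber [4] deduced the optimality of $B(\Lambda_h)$ from Montgomery's theorem [13]. Bétermin, Faulhuber and Steinerberger [2] proved the optimality of $A(\Lambda_h)$ at the same densities; see [6, 8] for the scope of these results.

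At a general density the frame operator belongs to a noncommutative rotation algebra, and no formula for its spectral bounds is available.

### 1.5. Proof technique

As in [3, 10], we work with a pre-Gramian. For a rectangular lattice it is totally positive, and shearing the lattice multiplies its entries by phases. As in [2, 13], we compare a lattice with its rhombic shear.

Suitable phases in a test vector strengthen the nearest-neighbour entries of the Gram matrix by a prescribed factor. We show that this gain outweighs the change of all other entries. The argument needs no formula for the extremal vectors, and it is the same for rational and irrational densities.

Geometrically, the shear is the classical Steiner symmetrization of a triangle [14]. If the base is the *second* shortest lattice vector, a single symmetrization forces an optimal triangle to be equilateral.

The proof contains numerical inequalities for explicit elementary functions of at most two variables. Decimal constants are rounded in the unfavourable direction.

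### 1.6. Outline

Section 2 introduces the operators and the test vectors. Section 3 provides the comparison of sheared lattices, and Section 4 proves the symmetrization principle. Section 5 excludes elongated lattices and proves the theorems.

## 2. The frame operator and the pre-Gramian

Throughout, $\delta=1+\varepsilon\ge1$.

### 2.1. The rotation algebra

Let $\mathcal A_\delta$ be the universal $C^*$-algebra generated by unitaries $W(n)$, $n\in\mathbb Z^2$, with
$$W(n)W(n')=e^{\pi i\delta(n_1n_2'-n_2n_1')}W(n+n').$$
Averaging over the dual action of $\mathbb T^2$ gives a faithful trace. Hence a family of representations is faithful whenever its joint kernel is invariant under this action. This applies to all representations used below.

For $\tau=x+iy$ with $y>0$, set
$$Q_\tau(n)=\frac{|n_1+n_2\tau|^2}{y},\qquad S_\tau=\sum_{n\in\mathbb Z^2}e^{-\pi\delta Q_\tau(n)/2}W(n).$$
Let $A(\tau)$ and $B(\tau)$ be the minimum and the maximum of the spectrum of $S_\tau$. They are continuous in $\tau$, and invariant under $SL_2(\mathbb Z)$ and under $\tau\mapsto-\bar\tau$.

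If $\Lambda$ is similar to $\mathbb Z+\tau\mathbb Z$, Janssen's representation [9, 11] identifies the frame operator with $\delta S_\tau$. Thus $A(\Lambda)=\delta A(\tau)$ and $B(\Lambda)=\delta B(\tau)$. The hexagonal lattice corresponds to $\tau_h=e^{\pi i/3}$.

Put $\chi(n)=(-1)^{n_1+n_2+n_1n_2}$. The unitaries $\widetilde W=\chi W$ satisfy the relations of $\mathcal A_\varepsilon$. For $\varepsilon>0$ they act as Weyl operators on the Fock space with weight $e^{-\pi|z|^2/\varepsilon}$. There $S_\tau$ is the Toeplitz operator with symbol
$$\Phi_\tau(z)=\sum_n\chi(n)e^{-\pi|\zeta_n|^2/2}e^{2\pi i\operatorname{Im}(\bar\zeta_nz)},\qquad\zeta_n=\frac{n_1+n_2\tau}{\sqrt y}.$$
Testing with the constant function gives
$$A(\tau)\le\Theta_\tau(1+2\varepsilon),\qquad\Theta_\tau(t)=\sum_n\chi(n)e^{-\pi tQ_\tau(n)/2}.\tag{2.1}$$
In particular, $\Theta_\tau(t)>0$ for all $t>1$.

### 2.2. The pre-Gramian

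We use the abbreviations
$$\kappa=\frac{2\pi y}\delta,\quad\beta=e^{-\kappa},\quad\rho=e^{-\pi\delta y/2},\quad a=e^{-\pi\delta/(2y)},\quad b=\rho a^{1/4},$$
$$w=\kappa\varepsilon,\quad\alpha=2\pi\varepsilon,\quad\gamma=\rho^4/\beta=e^{-(2+\varepsilon)w},\quad g(t)=\sqrt{\kappa/\pi}\,e^{-\kappa t^2}.$$
Define
$$D(p)=\sum_{l\in\mathbb Z}g(l-p)=\sum_{n\in\mathbb Z}a^{n^2}e^{2\pi inp}.$$
The maximum of $D$ is $D_+=D(0)$ and its minimum is $D_-=D(\frac12)$.

For $p\in\mathbb R$ let $p_j=p+\delta j$, and represent $\mathcal A_\delta$ on $\ell^2(\mathbb Z)$ by
$$(W(n)f)_j=e^{2\pi in_1(p_j-n_2\delta/2)}f_{j-n_2}.$$
Poisson summation in $n_1$ shows that $S_\tau$ is conjugate, by a diagonal unitary, to $G^*G$. Here $G$ is the pre-Gramian
$$G_{lj}=g(l-p_j)^{1/2}e^{2\pi ixlj}.$$
The diagonal entries of $G^*G$ are $D_j=D(p_j)$. Therefore
$$A(\tau)\le D_-,\qquad B(\tau)\ge D_+.\tag{2.2}$$

Write $x=\frac12-s$, and write $p_j+\delta/2=l_j+k_j$ with $l_j\in\mathbb Z$ and $|k_j|\le\frac12$. Given real numbers $\lambda_j$, define a real symmetric matrix by
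$$M^s_{j,j+m}=\rho^{m^2}\sum_{l}(-1)^{\sum_i(l-l_i)}g(l-c)\cos(2\pi s\xi_l),\qquad\xi_l=\sum_{i}(l-l_i-\lambda_i).\tag{2.3}$$
Here $m\ge0$, $c=(p_j+p_{j+m})/2$, and $i$ runs from $j$ to $j+m-1$. This matrix is the entrywise real part of a diagonal unitary conjugate of $G^*G$. Consequently
$$A(\tau)\le M^s\le B(\tau).\tag{2.4}$$

The matrix $M=M^0$ does not depend on the $\lambda_j$ and represents $S_{1/2+iy}$. Its spectral bounds, taken over all $p$, are
$$A_0=A(\tfrac12+iy),\qquad B_0=B(\tfrac12+iy).$$
We have $|M_{j,j+m}|\le\rho^{m^2}D_+$ and $M_{j,j+1}=J(k_j)\geq0$, where
$$J(k)=\rho\sum_l(-1)^lg(l-k)=2b\sum_{n\ge0}a^{n(n+1)}\cos(2n+1)\pi k.$$
The zero of $J$ at $k=\frac12$ is the zero of the Zak transform of the Gaussian.

### 2.3. Test vectors

Suppose that $\frac23\le y\le1$. Then $a<0.208$, $D_+<1.42$ and $\rho^5<0.00533$. Put $a'=a(1+4.1a^3)$ and $b'=b(1-3.01a^2)$. For $|k|\le\frac12$, the Fourier series give
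$$2b'\cos\pi k\le J(k)\le2b(1+1.01a^2)\cos\pi k,\qquad|J'(k)|\le2\pi b,$$
$$D_+-D(p)\le4a'\sin^2\pi p,\qquad D(p)-D_-\le4a'\cos^2\pi p.$$

**Lemma 2.1.** *Let $\frac23\le y\le1$.*

1. *Both $D_--A_0$ and $B_0-D_+$ are at least $\min\{b',b'^2/(4a')\}$.*
2. *Let $\varepsilon\le1$, $t>0$ and $\Delta=4a'\sin^2\pi\varepsilon+\rho^4D_+$. If $t(t+\Delta)<2J(\frac\varepsilon2)^2$, then $D_--A_0>t$. If $t(t+\Delta)<2J(\frac{1-\varepsilon}2)^2$, then $B_0-D_+>t$.*
3. *$B_0\ge1+2.38b$.*

*Proof.* (1) Compress $M$ to two consecutive sites with midpoint $c$, and put $C=\cos^2\pi c$. Put $C_0=\cos^2(\pi\delta/2)$ for the upper bound and $C_0=\sin^2(\pi\delta/2)$ for the lower bound. The determinant of the compression shows that the gap is at least $4a't$, provided that
$$t^2+2t(C_0+C-2C_0C)+(C-C_0)^2\le\frac{b'^2}{4a'^2}\,C.$$
If $C_0+t\le1$, choose $C=C_0+t$; the left side is then at most $4tC$. Otherwise choose $C=1$; the left side is then at most $4t^2$.

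(2) Compress $M$ to the span of $e_0$ and $e_{-1}+e_1$, with $p=\frac12$ and $p=0$ respectively.

(3) Test $M$ with the indicators of long intervals and average over $p$. This gives
$$B_0\ge1+\tfrac8\pi b\left(1-\tfrac{a^2}3\right)-2\sum_{m\ge2}\rho^{m^2}.$$
The resulting coefficient of $b$ is smallest at $\delta=1$, $y=\frac23$, where it exceeds $2.38$. ∎

Near the critical density we need a bound for $A$ that vanishes as $\varepsilon\to0$. Put
$$\delta'=1+2\varepsilon,\qquad\omega=\frac{2\pi y\varepsilon\delta}{\delta'}=w\Big(1+\frac{\varepsilon^2}{\delta'}\Big),\qquad y_1=\frac{3+\sqrt5}4=1.309\ldots$$

**Lemma 2.2.**

1. *If $0<\varepsilon\le\frac14$ and $\frac23\le y\le1$, then $A(\tau)\le1.16(1-e^{-\omega})D_-$.*
2. *If $0<\varepsilon\le0.3$ and $y\ge y_1$, then $A(\tau)\le3.495\,\varepsilon/\delta^2$.*

*Proof.* Let $\beta_1=e^{-2\pi y/\delta'}$. Poisson summation in $n_1$ gives
$$\Theta_\tau(\delta')=\sqrt{2y/\delta'}\sum_{r\in\mathbb Z+\frac12}\sum_{n\in\mathbb Z}\cos(4\pi xrn)\,\beta_1^{r^2+n^2}\big(e^{-4\omega n^2}-e^{-4\omega r^2}\big).$$
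Take absolute values. By (2.1), $A(\tau)\le\Theta_1(1+F+F')$, where
$$\Theta_1=2\sqrt{2y/\delta'}\,\beta_1^{1/4}(1-e^{-\omega}),\qquad F=2\beta_1(e^{-\omega}+e^{-2\omega}+e^{-3\omega}).$$
The quantity $F'$ collects the terms with $(|r|,|n|)\ne(\frac12,0),(\frac12,1)$. Its leading term is $\beta_1^2(1-e^{-9\omega})/(1-e^{-\omega})$.

(1) Here $F=2e^{-2\pi y-2\varepsilon\omega/\delta}(1+2\cosh\omega)\le6.3e^{-2\pi y}$ and $F'\le0.007$. Since $D_-\ge2\sqrt{2y/\delta}\,\beta^{1/4}$,
$$\log\frac{A(\tau)}{(1-e^{-\omega})D_-}\le\log(1.007+6.3e^{-2\pi y})+\frac{\pi y\varepsilon}{2\delta\delta'}-\frac12\log\frac{\delta'}\delta.$$
The right side is convex in $y$. It is below $0.147$ for $y=\frac23$ and below $0.138$ for $y=1$.

(2) Here $F+F'\le0.0053$, and $\Theta_1$ decreases in $y$. Moreover,
$$\frac{\delta^2\Theta_1}\varepsilon=4\pi y\sqrt{2y}\,e^{-\pi y/2}\Big(\frac{\delta^2}{\delta'}\Big)^{3/2}e^{-\pi y\varepsilon^2/\delta'}\,\frac{\sinh(\omega/2)}{\omega/2}.$$
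Using $\sinh t\le te^{t^2/6}$, this is at most $3.4053\,e^{0.0206}$ at $y=y_1$. ∎

## 3. Theta function tools

In Sections 3 and 4 we assume that $\frac23\le y\le1$ and $0<s\le\frac12$. Set
$$\sigma=2\sin^2\pi s,\qquad\psi(\xi)=\frac{1-\cos2\pi s\xi}\sigma,\qquad\eta=\frac{\vartheta_4(\pi s,\beta)}{\vartheta_4(0,\beta)}-1.$$
The first factor in the product formula for $\vartheta_4$ gives
$$\eta\ge2\beta\sigma/(1-\beta)^2.\tag{3.1}$$
We have $\psi(\xi)\le\xi^2$ for $|\xi|\ge1$, and $\psi(\xi)\le\sin^2(\pi\xi/2)$ for $|\xi|\le1$. Hence $\psi(\xi)\le\min\{\xi^2+\frac13,\,2.5\xi^2\}$ for all real $\xi$.

### 3.1. Choice of the phases

**Lemma 3.1.** *Let $\eta_j=\eta$. Then there is a $\lambda_j$ between $0$ and $k_j$ such that*
$$M^s_{j,j+1}=(1+\eta_j)J(k_j).$$
*If $\beta\le0.1$, the same holds for every $\eta_j\in[\eta,\ \eta\cosh2\kappa k_j]$.*

*Proof.* Write $k=k_j$ and $Z(\lambda)=M^s_{j,j+1}/J(k)$. We may assume that $|k|<\frac12$, since the endpoints follow by compactness. By the intermediate value theorem, it suffices to bound $Z(k)$ from above and $Z(0)$ from below.

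We use the classical expansion [17, Ch. XXI] with nome $q$,
$$\frac{\vartheta_1'(0)\vartheta_1(u+t)}{\vartheta_1(u)\vartheta_1(t)}=\cot u+\cot t+4\sum_{m,n\ge1}q^{2mn}\sin(2mu+2nt),\qquad|\operatorname{Im}u|,|\operatorname{Im}t|<\log\tfrac1q.$$

Put $t=s\log(1/a)$. By Poisson summation, $Z(k)=a^{s^2}\operatorname{Re}\,[\vartheta_2(\pi k+it,a)/\vartheta_2(\pi k,a)]$. Shifting $u$ by $\pi/2$ in the expansion shows that this is a positive multiple, independent of $k$, of
$$\coth t+4\sum_{n\ge1}\sinh(2nt)\operatorname{Re}\frac{a^{2n}e^{2\pi ik}}{1+a^{2n}e^{2\pi ik}}.$$
Each summand is largest at $k=0$, where $Z=1+\eta$. Thus $Z(k)\le1+\eta$.

Next, $Z(0)=\operatorname{Re}\,[\vartheta_4(\pi s+i\kappa k,\beta)/\vartheta_4(i\kappa k,\beta)]$. Shifting $u$ by the imaginary half-period gives $Z(0)=\sum_{m\ge0}c_m\cosh2m\kappa k$, where
$$c_0=\prod_{n\ge1}\Big(1+\frac{2\sigma\beta^{2n}}{(1-\beta^{2n})^2}\Big),$$
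$$c_m=4c_0\sin\pi s\sum_{n\ge1}\beta^{m(2n-1)}\sin(2n-1)\pi s\ \ge\ \frac{2\sigma c_0\beta^m}{1+\beta^{2m}}\qquad(m\ge1).$$
Hence $Z(0)\ge\sum c_m=1+\eta$. Furthermore,
$$Z(0)-1-\eta\cosh2\kappa k\ge(3c_2-c_0+1)(\cosh2\kappa k-1),$$
and the right side is nonnegative for $\beta\le0.1$. ∎

### 3.2. The comparison

Let $\Omega=\operatorname{diag}(\Omega_j)$ be bounded and positive, and suppose that the numbers $\eta_j=\frac12(\Omega_j+\Omega_{j+1})$ are admissible in Lemma 3.1. Choose the phases accordingly, and define
$$R=\tfrac12(\Omega M+M\Omega)+M-M^s.$$
Then $R_{jj}=\Omega_jD_j$ and $R_{j,j+1}=0$. For $m\ge2$, in the notation of (2.3),
$$R_{j,j+m}=\rho^{m^2}\sum_l(-1)^{\sum_i(l-l_i)}g(l-c)\big[\bar\Omega+\sigma\psi(\xi_l)\big],\qquad\bar\Omega=\tfrac12(\Omega_j+\Omega_{j+m}).\tag{3.2}$$

Choose parameters $p$ and real unit vectors $f$ with $\langle Mf,f\rangle\to A_0$. Then $(M-A_0)f\to0$, and (2.4) gives
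$$A(\tau)\le A_0-\liminf\langle(R-A_0\Omega)f,f\rangle.\tag{3.3}$$
Similarly, if $\langle Mf,f\rangle\to B_0$, then
$$B(\tau)\ge B_0+\liminf\langle(B_0\Omega-R)f,f\rangle.\tag{3.4}$$
We may use different matrices $\Omega$ in the two estimates.

### 3.3. The remaining entries

Put $N_{j,m}=\sum_lg(l-c)\psi(\xi_l)$ and $N_j=N_{j-1,2}$. Let $\theta_j\in[-\pi,\pi]$ be congruent to $2\pi(p_j-\frac12)$ modulo $2\pi$, and put $z_j=1-\cos\theta_j$. Modulo $2\pi$ we have
$$\theta_{j+1}\equiv\theta_j+\alpha,\qquad2\pi k_j\equiv\theta_j+\alpha/2.$$
For $\varepsilon\le\frac12$, call $j$ *regular* if $l_j-l_{j-1}=1$, and *exceptional* if $l_j-l_{j-1}=2$. Regular sites satisfy $|\theta_j|\le\pi-\alpha/2$, and exceptional sites satisfy the reverse inequality.

**Lemma 3.2.**

1. *$N_{j,m}\le m^2h+D_+/3$, where $h=\sum_{n\in\mathbb Z}a^{n^2}\big(\frac1{2\kappa}+\frac14+\frac{\pi^2n^2}{\kappa^2}\big)$. For $2\le\kappa\le2\pi$ one has $h\le0.58$.*
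2. *If $\varepsilon\le\frac12$, then $N_j\le\nu_jD_j$, where $\nu_j=1.003+z_j/16+3\varepsilon^2$.*
3. *If $w\le\frac14$, then $N_j/D_j\le N^0/D_-+0.08z_j+1.5\varepsilon^2$, where $N^0=\sum_{n\in\mathbb Z+1/2}g(n)\psi(2n)$.*

*Proof.* (1) We have $\xi_l=m(l-c+o)$ with $|o|\le\frac12$. The Fourier transform of $g(t)(t+o)^2$ at $n$ is $a^{n^2}\big(\frac1{2\kappa}+(o-i\pi n/\kappa)^2\big)$. Apply Poisson summation and $\psi(\xi)\le\xi^2+\frac13$.

(2) Put $\Sigma=\lambda_{j-1}+\lambda_j$. Let $j$ be regular. By symmetry, assume that $k=\theta_j/(2\pi)\ge0$, and put $X=\kappa k$. Then $k_{j-1}=k-\varepsilon/2$, $k_j=k+\varepsilon/2$, and $\xi_l=n-\Sigma$ with $n$ odd. Pairing $n$ with $-n$ gives
$$N_j/D_j=\sum_{n>0\text{ odd}}P_n(X)\psi_n.$$
Here the probabilities $P_n(X)$ are proportional to $\beta^{n^2/4}\cosh nX$, and
$$\psi_n=\psi(n)+\frac{\cos(2\pi sn)(1-\cos2\pi s\Sigma)-\sin(2\pi sn)\sin(2\pi s\Sigma)\tanh nX}\sigma.\tag{3.5}$$
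For $t=\pi s$ and $|\Sigma|\le1$ one has
$$\cos2t\,\sin(t|\Sigma|)\le\tfrac{|\Sigma|}2\sin2t\,\cos t\Sigma,\qquad\sin2t\,\sin(2t|\Sigma|)\le2|\Sigma|\sigma.$$
Therefore $\psi_1\le1+(\Sigma^2-2\Sigma\tanh X)_+$. For $n\ge3$, the bound $\psi(\xi)\le\xi^2$ gives $\psi_n\le n^2+\Sigma^2-2n\Sigma\tanh nX$.

Recall that each $\lambda_i$ lies between $0$ and $k_i$, and note that $k\le\tanh X\le\kappa k$. If $k\ge\varepsilon/2$, then $0\le\Sigma\le2k$. Otherwise $|\Sigma-k|\le\varepsilon/2$. In both cases
$$\psi_n\le n^2(1+e),\qquad e=\frac{\kappa^2\varepsilon^2}{4(2\kappa-1)}\le0.86\varepsilon^2.$$
Also,
$$\sum n^2P_n(X)\le1+8.1\beta^2+8.1\beta^2(2\cosh2X-2).$$
The quotient $(\cosh2X-1)/z_j$ increases with $\theta_j$, and $2X\le\kappa-w$. Hence the last term is at most
$$\frac{8.1e^{-2\pi y}z_j}{1+\cos\pi\varepsilon}\le\frac{z_j}{16}+0.31\varepsilon^2.$$
Since $8.1\beta^2\le0.003+0.2\varepsilon^2$, the claim follows for regular sites.

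At an exceptional site, $|\Sigma|\le\frac12$ and $\xi_l+\Sigma$ is even. The term with $\xi_l=-\Sigma$ has $\psi\le\frac12$. Its two neighbours have $\psi\le\frac{25}4$, and their total relative weight is at most $\zeta=2\beta\cosh w$. Thus
$$\frac{N_j}{D_j}\le0.506+\frac{5.75\,\zeta}{1+\zeta}.$$
This bound is largest at $y=\frac23$. It is at most $1+3\varepsilon^2$, and it is below $1$ for $\varepsilon\le\frac15$.

(3) The last bound settles the exceptional sites. At regular sites, (3.5) also gives
$$\psi_n\le\psi(n)+2.5\Sigma^2+2n^2|\Sigma|X,\qquad|\Sigma|\le2k+\varepsilon/2.$$
For $n\ge3$ we have $P_n(X)\ge P_n(0)$. Use this new bound on the weight $P_n(0)$, and use $n^2(1+e)$ on the weight $P_n(X)-P_n(0)$. The computation in (2) then applies with $N^0/D_-$ in place of $1+8.1\beta^2$. The additional error is at most
$$1.01\beta^2(10+36\kappa)(k+\varepsilon/4)^2\le0.015z_j+0.01\varepsilon^2.\qquad∎$$

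## 4. Symmetrization

**Theorem 4.1.** *Let $\delta\ge1$, $\frac23\le y\le1$ and $0\le x<\frac12$. Then $B(x+iy)>B(\frac12+iy)$. If $\delta>1$, then also $A(x+iy)<A(\frac12+iy)$.*

The proof occupies this section. For the constant choice $\Omega_j=\eta$, formulas (3.1) and (3.2) give $\|R-\eta\operatorname{diag}(D_j)\|\le\eta L$, where
$$L=\gamma\sum_{m\ge2}\rho^{m^2-4}\Big(2\beta D_++(1-\beta)^2\sup_jN_{j,m}\Big).$$
By (3.3) and (3.4), the assertion for $A$ holds if $D_--A_0>L$, and the assertion for $B$ holds if $B_0-D_+>L$.

Put $L_1=L/b$ and $L_2=aL/b^2$. We shall use the identities
$$\log\frac\gamma b=\frac{2\pi y}\delta-\frac{\pi\delta}2\Big(3y-\frac1{4y}\Big),\qquad\log\frac{a\gamma}{b^2}=\frac{2\pi y}\delta-\frac{\pi\delta}2\Big(2y+\frac1{2y}\Big).\tag{4.1}$$
Both quantities decrease in $\delta$. For $\frac54\le\delta\le\frac32$, the first decreases in $y$ and the second increases in $y$. This remains true after adding $\log D_+$.

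### 4.1. Both bounds for $\delta\ge3/2$

Here $\kappa\le4\pi/3$, and Lemma 3.2(1) gives $L\le2.55\gamma$. The extreme case is $\kappa=4\pi/3$.

First let $\delta=\frac32+t$ with $0\le t\le\frac16$. By (4.1),
$$L_1\le0.905e^{-4t},\qquad L_2\le0.466e^{-4.7t}.$$
Since $\Delta\le4.13a$, we obtain
$$\frac{L(L+\Delta)}{b^2}\le2.75e^{-4.7t}<3.78(1-\pi t)\le\frac{2J(\varepsilon/2)^2}{b^2}\le\frac{2J((1-\varepsilon)/2)^2}{b^2}.$$
Lemma 2.1(2) now gives both assertions.

For $\delta\ge\frac53$ we have $L_1<0.47$ and $4L_2<0.86$, whereas $b'/b$ and $ab'^2/(a'b^2)$ exceed $0.96$. In this range Lemma 2.1(1) applies.

### 4.2. The lower bound for $1<\delta\le3/2$

**Case 1: $\varepsilon=\frac14+t$ with $0\le t\le\frac14$.** Lemma 3.2 gives $L\le(1.13+3\varepsilon^2)\gamma D_+$. By (4.1) we obtain the following bounds.

| range | $L_1\le$ | $L_2\le$ |
|---|---|---|
| $\frac23\le y\le0.8$ | $1.72e^{-2.9t}$ | $1.10e^{-4.2t}$ |
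| $0.8\le y\le1$ | $1.44e^{-4t}$ | $1.91e^{-5.2t}$ |

Moreover, $\Delta\le(2.13+12.6t)a$. Since $\varepsilon/2\le\frac14$, the series for $J$ gives
$$2J(\varepsilon/2)^2/b^2\ge3.84(1+\cos\pi\varepsilon)\ge6.55-10.9t.$$
In both rows, $L_1^2+(2.13+12.6t)L_2\le6.15-10.9t$. Hence Lemma 2.1(2) applies.

**Preparation for $\varepsilon\le\frac14$.** Put $v=e^{-w}$ and $u=1-1.16(1-e^{-\omega})$. By Lemma 2.2(1), $D_j-A_0\ge uD_j$.

The function $e^{\kappa p^2}D(p)$ is log-convex, and $D_{j\pm1}=D(p_j\pm\varepsilon)$. Hence $\rho^4D_j\le\beta v^2\sqrt{D_{j-1}D_{j+1}}$, and
$$2|R_{j-1,j+1}f_{j-1}f_{j+1}|\le\eta v^2\,\tilde\nu_j\,\frac{D_{j-1}f_{j-1}^2+D_{j+1}f_{j+1}^2}2,\qquad\tilde\nu_j=\frac{2\beta}\eta\Big(\bar\Omega+\sigma\frac{N_j}{D_j}\Big).\tag{4.2}$$

**Case 2: $\varepsilon\le\frac14$ and $w\ge\frac14$.** Take $\Omega_j=\eta$. Then $\tilde\nu_j\le1.13+3\varepsilon^2$. By Lemma 3.2(1), the entries with $m\ge3$ have absolute row sums at most $0.04\,\eta v^2D_-$. Thus
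$$\langle(R-A_0\Omega)f,f\rangle\ge\eta\big(u-v^2(1.17+3\varepsilon^2)\big)\sum_jD_jf_j^2.$$
We have $w\le1.26$, $\omega\le1.042w$ and $3\varepsilon^2\le\min\{0.27w^2,0.19\}$. It follows that
$$u/v^2\ge1.16e^{0.958w}-0.16e^{2w}>1.17+3\varepsilon^2.$$
The margin is smallest at $w=\frac14$, where the bounds are $1.21$ and $1.187$. The assertion follows from (3.3).

**Case 3: $0<w\le\frac14$.** Now $A_0$ is of order $w$, and the entries with $m\ge3$ take part in an exact cancellation. We have $\varepsilon\le0.254w$, $\alpha\le1.6w$ and $\beta\le0.0195$. Choose
$$\Omega_j=\eta\Big(2-\frac{\cos\theta_j}{\cos(\alpha/2)}\Big)\ge\eta(1-0.33w^2+z_j).$$
Then $\eta_j=\eta(2-\cos2\pi k_j)$, which is admissible because $\kappa\ge\pi$. Conjugate all matrices by $\operatorname{diag}((-1)^j)$, and let $f$ be as in (3.3).

*Step 1. The vector $f$ varies slowly.* We have
$$S_{1/2+iy}=\Theta_{1/2+iy}(\delta)-\sum_{n\ne0}\chi(n)e^{-\pi\delta Q_{1/2+iy}(n)/2}\big(1-\operatorname{Re}\widetilde W(n)\big).$$
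The first term is positive, and $\chi(n)=-1$ unless $n\in2\mathbb Z^2$. Absorb the even multiples of each primitive vector $n$ by means of
$$1-\operatorname{Re}\widetilde W(rn)\le r^2(1-\operatorname{Re}\widetilde W(n)).$$
This costs at most $4\%$ of the coefficient of $n$. Keeping only the vectors $\pm(0,1)$ and $\pm(-1,1)$, we get
$$4-4\sum_j\cos(\pi k_j)f_jf_{j+1}\le\frac{\langle Mf,f\rangle}{0.96\,b}.$$
The left side dominates $\sum_j(f_j-f_{j+1})^2$, since $|2\cos\pi k_j-1|\le1$. Lemma 2.2(1) and $D_-\le4.8b$ therefore give, eventually,
$$\sum_j(f_j-f_{j+1})^2\le6w.\tag{4.3}$$

*Step 2. The cancellation.* Define
$$F_m(k,\Sigma)=\sum_{n\in\mathbb Z+(m+1)/2}(-1)^{m+mn}g(n-k)\big[\eta+\sigma\psi(mn-\Sigma)\big].$$
The summand of $\sum_{m\in\mathbb Z}\beta^{m^2/4}F_m(0,0)$ changes sign when $m/2$ and $n$ are interchanged. Hence this sum vanishes. We have
$$F_0(0,0)=\eta D_-,\qquad F_1(0,0)=0,\qquad F_2(0,0)=-\eta D_--\sigma N^0.$$
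Consequently
$$\frac{2\beta}\eta\Big(\eta+\sigma\frac{N^0}{D_-}\Big)=1+E,\qquad E=\sum_{m\ge3}E_m,\qquad E_m=\frac{2\beta^{m^2/4}F_m(0,0)}{\eta D_-}.$$
By (3.1), $|E_3|\le10\beta^2$ and $\sum m^2|E_m|\le92\beta^2\le0.035$.

Lemma 3.2(3) and the inequality $\bar\Omega/\eta\le1+z_j+\alpha^2/2$, valid for $m=2$, now give
$$\tfrac12(\tilde\nu_{j-1}+\tilde\nu_{j+1})\le1+E+0.12z_j+0.3w^2.\tag{4.4}$$

*Step 3. The entries with $m\ge3$.* For the entry $(j,j+m)$ let $t=\max|k_i|$, taken over $j\le i<j+m$. If $t\le\frac14$, the $l_i$ are consecutive integers. Apart from the term containing $\bar\Omega-\eta$, the entry then equals $\rho^{m^2}F_m(k,\Sigma)$, with $|k|\le t$ and $|\Sigma|\le mt$.

The function $F_m$ is entire and even, and $|\psi(\xi)|\le\psi(\operatorname{Re}\xi)+\sinh^2(\frac\pi2\operatorname{Im}\xi)$. By the proof of Lemma 3.2(1), on the complex polydisc $|k|\le\frac14$, $|\Sigma|\le\frac m4$ we have $|F_m|\le\eta C_m$, where
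$$C_m=\frac{e^{\kappa/16}}{2\beta}\Big(0.58m^2+\big(2\beta+\tfrac13+\sinh^2\tfrac{\pi m}8\big)D_+\Big).$$
The same bound applies to the entries with $t>\frac14$. By the Schwarz lemma, replacing an entry by $\rho^{m^2}F_m(0,0)$ causes an error of at most $32\eta\rho^{m^2}C_m\min\{t,\frac14\}^2$.

For either endpoint $i$ of the entry,
$$\min\{t,\tfrac14\}^2\le z_i/8+2(m-\tfrac12)^2\varepsilon^2.$$
Also $2\rho^9C_3\le0.0704\,v^2D_-$, and the terms with $m\ge4$ change the sums below by less than $1\%$. Including the terms with $\bar\Omega-\eta$, the errors in row $i$ sum to at most
$$\eta v^2D_-(0.29z_i+1.9w^2).\tag{4.5}$$

Finally, $\rho^{m^2}=\beta^{m^2/4}v^{(2+\varepsilon)m^2/4}$, and (4.3) gives $1-\sum_jf_jf_{j+m}\le3m^2w$. Hence the constant entries contribute at least
$$\eta v^2D_-\Big(E-3.52w\sum m^2|E_m|\Big)\ge\eta v^2D_-(E-0.125w).\tag{4.6}$$

*Step 4.* Combine (4.2) with (4.4)–(4.6). The terms with $E$ cancel, up to $|E|(D_j-D_-)\le0.004z_jD_j$. We obtain
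$$\langle(R-A_0\Omega)f,f\rangle\ge\eta\sum_jD_jf_j^2\Big[u(1-0.33w^2+z_j)-v^2(1+0.125w+2.2w^2+0.42z_j)\Big].$$
Since $u/v^2\ge1+0.835w+0.2w^2$, the bracket is at least $v^2w(0.71-2.4w)>0$. The assertion for $A$ follows from (3.3).

### 4.3. The upper bound for $1\le\delta\le3/2$

The extremal vectors may now concentrate where $J$ is small, so we use the full range of Lemma 3.1. Put $\mu=y/\delta$ and
$$\Omega_j=\eta\,\frac{\cosh2\mu\theta_j}{\cosh w}.$$
If $|k_j|+\varepsilon/2\le\frac12$, then $\eta_j=\eta\cosh2\kappa k_j$. Otherwise $\eta_j$ is smaller, but at least $\eta$ by convexity. So this choice is admissible.

Let $\iota=1$ if $\varepsilon\le\frac16$, and $\iota=0$ otherwise. To the form in (3.4) we add $\iota\eta\gamma\langle(B_0-M)f,f\rangle$, which tends to zero. The diagonal of the resulting form is $\Omega_j'(B_0-D_j)$, where $\Omega_j'=\Omega_j+\iota\eta\gamma$.

**Step 1. The off-diagonal entries.** By Lemma 3.2(1), the entries with $m\ge3$ have absolute row sums at most $0.04\,\eta\gamma$.

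The entry $(j-1,j+1)$ has two parts. The first has modulus $\frac12(\Omega'_{j-1}+\Omega'_{j+1})\rho^4D_j$. The ratio of these two weights is at most $\min\{e^{4w},e^\kappa\}$. Hence the first parts cost at most $T\sum\Omega_j'f_j^2$, where
$$T=2\rho^4D_+\cosh\min\{2w,\kappa/2\}.$$

The second part has modulus $\rho^4\sigma N_j\le T_j:=\frac12\eta\gamma\nu_jD_j$. *At regular sites it is nonnegative.* Its contribution there is therefore at least
$$-T_j\big[(f_{j-1}-t_jf_j)^2+(f_{j+1}-t_jf_j)^2\big]$$
for any $t_j$, because $-2f_{j-1}f_{j+1}\le\frac12(f_{j-1}-f_{j+1})^2$. At exceptional sites the same bound holds with $t_j=0$.

Put $\hat J_j=J(\theta_j/2\pi)$ at regular sites and $\hat J_j=0$ at exceptional sites. Choose $t_j$ so that $T_jt_j=\frac12\iota\eta\gamma\hat J_j$. The nearest-neighbour terms then combine to
$$\iota\eta\gamma\sum_j\big(\hat J_j+\hat J_{j+1}-2J(k_j)\big)f_jf_{j+1}.$$
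Since $|J'|\le2\pi b$, and $|k_j|\ge\frac12-\varepsilon$ next to an exceptional site, these coefficients have modulus at most $b\alpha$ when $\iota=1$. The new diagonal terms satisfy
$$2T_jt_j^2\le\iota\eta\gamma\hat J_j^2/D_-\le0.1\,\iota\eta\gamma(1+\cos\theta_j).$$

Put $H=1/(\gamma\cosh w)$. It suffices to prove, at every site $j$ and with $\theta=\theta_j$, that
$$(\iota+H\cosh2\mu\theta)(B_0-D_j-T)>\tfrac12(\nu_{j-1}D_{j-1}+\nu_{j+1}D_{j+1})+0.04+\iota\big(0.1(1+\cos\theta)+b\alpha\big).\tag{4.7}$$

**Step 2. Reduction to four inequalities.** Put $\bar D=\frac12(D_++D_-)$, so that $D_j\le\bar D-\frac12(D_+-D_-)\cos\theta_j$. One has $T+\bar D-1\le0.26b$, the extreme case being $\varepsilon=\frac14$, $y=\frac23$. Lemma 2.1(3) therefore gives $B_0-\bar D-T\ge2.12b$.

Let $|\theta|\le\pi/2$. The left side of (4.7) is at least
$$\big(\iota+H+4\mu^2H(1-\cos\theta)\big)(2.12b+2a\cos\theta),$$
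which is concave in $\cos\theta$. The right side is at most
$$1.14+3\varepsilon^2D_+-(2a+0.09)\cos\alpha\cos\theta+\iota\big(0.1(1+\cos\theta)+b\alpha\big),$$
which is linear in $\cos\theta$. So it suffices to check the endpoints:
$$(\iota+H)(2.12b+2a)>1.14+3\varepsilon^2D_+-(2a+0.09)\cos\alpha+\iota(0.2+b\alpha),\tag{4.8}$$
$$\big(\iota+H(1+4\mu^2)\big)\,2.12b>1.14+3\varepsilon^2D_++\iota(0.1+b\alpha).\tag{4.9}$$

Now let $|\theta|=\pi-\phi$ with $0\le\phi\le\pi/2$. The right side of (4.7) is at most
$$K=(1.13+3\varepsilon^2)D_++0.04+\iota(0.1+b\alpha).$$
We have $\cosh2\mu\theta\ge e^{-2\mu\phi}/(2\beta)$. Since $\frac49\le\mu\le1$, we also have
$$e^{2\mu\phi}\le1.25\cos\phi+e^{\pi\mu}(1-\cos\phi).$$
Finally,
$$B_0-D_j-T\ge(B_0-D_+-T)\cos\phi+2.12b(1-\cos\phi).$$
So it suffices that
$$1.06\,bH\beta^{-1/2}>K,\tag{4.10}$$
$$B_0-D_+>T+2.5\beta K/H.\tag{4.11}$$

**Step 3. Verification.** In (4.8)–(4.10), the quotient of the right side by the left side decreases in $y$. It also decreases in $\varepsilon$ on each of the intervals $[0,\frac16]$ and $(\frac16,\frac12]$. At $y=\frac23$ it has the following upper bounds.

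| | (4.8) | (4.9) | (4.10) |
|---|---|---|---|
| $\varepsilon=0$ | 0.89 | 0.80 | 0.89 |
| $\varepsilon\downarrow\frac16$ | 0.83 | 0.56 | 0.49 |

For (4.11), Lemma 2.1(1) gives $B_0-D_+\ge b'^2/(4a')$, because $a\ge0.34b$. Since $\rho^4a=b^4$, it suffices that $q_1+q_2<1$, where
$$q_1=8b^2D_+C_a\cosh\min\{2w,\kappa/2\},\qquad q_2=10b^2KC_a\cosh w,\qquad C_a=\frac{1+4.1a^3}{(1-3.01a^2)^2}.$$
The next table gives upper bounds over $\frac23\le y\le1$, together with the points $(\varepsilon,y)$ at which the suprema occur.

| range of $\varepsilon$ | $q_1$ | $q_2$ |
|---|---|---|
| $[0,\frac1{10}]$ | $0.39$ at $(0,\frac23)$ | $0.60$ at $(0,\frac23)$ |
| $[\frac1{10},\frac16]$ | $0.41$ at $(\frac16,1)$ | $0.49$ at $(\frac1{10},\frac23)$ |
| $(\frac16,\frac12]$ | $0.55$ at $(\frac14,1)$ | $0.38$ at $(\frac16,\frac23)$ |

Thus (4.7) holds with a margin independent of $j$ and $p$. By (3.4), $B(\tau)>B_0$. This completes the proof of Theorem 4.1. ∎

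## 5. Proof of Theorem 1.1

### 5.1. Elongated lattices

**Proposition 5.1.** *Let $\delta\ge1$ and $y\ge y_1$. Then $B(\tau)>B(\tau_h)$. If $\delta>1$, then also $A(\tau)<A(\tau_h)$.*

*Proof.* Put $a_1=e^{-1.2\delta}\le a$ and $q=e^{-\pi\delta/\sqrt3}$. By (2.2) and the monotonicity of $D_\pm$ in $a$,
$$B(\tau)\ge1+2a_1,\qquad A(\tau)\le1-2a_1+2a_1^4.\tag{5.1}$$

**Step 1. The first shell.** Let $\pm n^{(1)},\pm n^{(2)},\pm n^{(3)}$ be the minimal vectors of $Q_{\tau_h}$, with $\sum n^{(i)}=0$. Put $W_i=W(n^{(i)})$ and $V=\sum_i(W_i+W_i^*)$. Then
$$\|S_{\tau_h}-1-qV\|\le7q^3.$$
With $c=\cos\pi\delta$, the commutation relations give
$$V^2=\sum_i(W_i+W_i^*)^2+2c(V+V'),$$
where $V'$ is the sum over the six vectors of the second shell. Hence
$$\|V-c\|\le\sqrt{c^2+12|c|+12}.\tag{5.2}$$

Moreover, $W_1W_2W_3=e^{\pm\pi i\delta}$. Apply the spectral bound for a triangle with this flux to the three vectors $f$, $W_1f$ and $W_1W_2f$. For $1\le\delta\le2$ this gives
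$$V\le6\cos\big(\pi(2-\delta)/3\big)\le3+5.45\varepsilon.\tag{5.3}$$

**Step 2. The range $\delta\ge11/8$.** By (5.2) and $\|V\|\le6$ we obtain the following bounds.

| $\delta$ | $[\frac{11}8,\frac{13}8]$ | $[\frac{13}8,\frac74]$ | $[\frac74,1.85]$ | $[1.85,\infty)$ |
|---|---|---|---|---|
| $\lVert V\rVert+7q^2\le$ | 4.53 | 5.31 | 5.75 | 6.01 |
| $(2a_1-2a_1^4)/q\ge$ | 4.61 | 5.40 | 5.84 | 6.21 |

Both assertions now follow from (5.1).

**Step 3. The upper bound for $\delta\le11/8$.** By (5.2) and (5.3), $V\le\min\{4,\,3+5.45\varepsilon\}$. Considering $\varepsilon\le0.18$ and $\varepsilon\ge0.18$ separately, we find
$$\min\{4,\,3+5.45\varepsilon\}+7q^2<3.694+2.26\varepsilon\le2a_1/q.$$
Hence $B(\tau_h)<B(\tau)$.

**Step 4. The lower bound for $1<\delta\le11/8$.** Let $\sigma_h$ be the Weierstrass function of the hexagonal lattice $\{\zeta_n\}$ of covolume one. The Fourier expansion of the Abrikosov lattice (see [1]) states that
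$$\Phi_{\tau_h}(z)=C\pi|\sigma_h(z)|^2e^{-\pi|z|^2}.$$
Comparing the terms of second order at $z=0$ gives
$$C=-\pi\sum_n\chi(n)|\zeta_n|^2e^{-\pi|\zeta_n|^2/2}>3.77.$$
Put $t=\pi|z|^2$. On the Voronoi cell of the origin we have $t\le1.21$. Grouping the Weierstrass product into orbits of six points gives $|\sigma_h(z)/z|^2\ge1-0.045t^3$ there. Thus
$$\Phi_{\tau_h}(z)\ge3.77\,\Psi(t),\qquad\Psi(t)=te^{-t}(1-0.045t^3).$$

The disc $t\le0.89$ lies in the cell, and $\Psi$ is increasing on it. On the rest of the cell, $\Psi\ge0.33$. Monomials are orthogonal on the disc, and the constant function has the smallest weighted mean of $\Psi$. That mean is
$$\Psi_\varepsilon=\frac{\int_0^{0.89}\Psi(t)e^{-t/\varepsilon}\,dt}{\int_0^{0.89}e^{-t/\varepsilon}\,dt}<0.33.$$
Apply this estimate to every cell by means of the Weyl translations. We obtain $A(\tau_h)\ge3.77\,\Psi_\varepsilon$.

Put $U=0.89\,\delta/\varepsilon$. The mean of $t^3$ for the density $te^{-\delta t/\varepsilon}$ on $[0,0.89]$ is at most $\frac25(0.89)^3$. Hence, for $\varepsilon\le0.3$,
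$$\Psi_\varepsilon\ge0.9873\,\frac\varepsilon{\delta^2}\Big(1-\frac{1+U-e^{0.89}}{e^U-e^{0.89}}\Big)\ge0.934\,\frac\varepsilon{\delta^2}.$$
So $A(\tau_h)\ge3.52\,\varepsilon/\delta^2>A(\tau)$ by Lemma 2.2(2).

Since $\Psi_\varepsilon$ increases with $\varepsilon$, we have $A(\tau_h)\ge0.624$ for $0.3\le\varepsilon\le\frac38$. In this range (5.1) gives $A(\tau)\le0.619$. ∎

### 5.2. Conclusion

*Proof of Theorem 1.1.* Every lattice is represented, up to rotation and reflection, by a point of
$$\mathcal F=\{\tau=x+iy:\ 0\le x\le\tfrac12,\ |\tau|\ge1\}.$$
By Proposition 5.1 and continuity, $A$ has a maximizer and $B$ has a minimizer on $\mathcal F$, and every such point satisfies $y<y_1$.

Let $\tau$ be an optimizer for one of the two bounds. The point
$$\tau'=1/\bar\tau=x'+iy'$$
describes the same lattice, up to isometry, with its second shortest basis vector as base. We have $0\le x'\le\frac12$ and
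$$1\ge y'=\frac y{|\tau|^2}\ge\frac y{1/4+y^2}\ge\frac23.$$
If $x'<\frac12$, Theorem 4.1 shows that $\frac12+iy'$ is strictly better than $\tau'$. Therefore $x'=\frac12$, which means that $2x=|\tau|^2$. Since $2x\le1\le|\tau|^2$, it follows that $\tau=\tau_h$. ∎

*Proof of Theorem 1.2.* The argument for $B$ applies without change at $\delta=1$. For $\delta<1$, the Gram matrix of $\mathcal G(\varphi,\Lambda)$ is unitarily equivalent to the regular representation of $S_\tau\in\mathcal A_{1/\delta}$. Its spectral bounds are the two Riesz bounds, and the upper one equals $B(\Lambda)$. The claim is therefore the result just proved, at density $1/\delta$. ∎
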